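\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\sE{\mathsf{E}}
\def\sF{\mathsf{F}}
\def\be{\mathfrak{e}}
\def\bff{\mathfrak{f}}
\def\Aug{\mathrm{Aug}}
\def\wri{\mathrm{wr}}
\def\dlog{d\log}

\title{Decorated local systems and the augmentation variety of a link.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset S^3$ be an oriented link with $r$ components, and let $V_K\subset(\C^*)^{2r+1}$ be the augmentation variety of its knot contact homology. We prove that $V_K$ has dimension $r+1$, and that it is isotropic for each value of the parameter $U$. This settles Ng's conjecture that every knot has an augmentation polynomial, and the conjecture of Aganagic, Ekholm, Ng and Vafa that the augmentation variety is Lagrangian.

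For a knot, one branch of $V_K$ is then computed to all orders from the HOMFLY-PT polynomials of its cables. The first-order term is the one predicted by Ng. The corresponding factor of the augmentation polynomial divides the classical limit of every recurrence for the colored HOMFLY-PT polynomials.

The main step rewrites the equations of an augmentation as one relation between two matrix concomitants of a decorated local system.
\end{abstract}

\maketitle

\section{Introduction}
This paper computes the dimension of the augmentation variety of a link, and finds the HOMFLY-PT polynomial inside it.

\subsection{Augmentation varieties}
Knot contact homology assigns to an oriented link $K$ with $r$ components a differential graded algebra, whose coefficients are Laurent polynomials in $\lambda_1,\mu_1,\dots,\lambda_r,\mu_r$ and $U$ \cite{Ng11,EENS13,Ng14}. The values of these variables under complex augmentations form a constructible set
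\[ V_K\subset(\C^*)^{2r+1},\]
called the \emph{augmentation variety}. Its equations are recalled in Section \ref{section: aug}. For the unknot, it is the surface $(1-\lambda)(1-\mu)=1-U$.

Let $P_K(a,z)$ be the HOMFLY-PT polynomial, normalized by $aP_{+}-a^{-1}P_{-}=zP_{0}$ and $P_{\mathrm{unknot}}=1$. For a knot, write
\[ \gamma_K(U):=P_K(U^{-1/2},0)\in\Z[U^{\pm1}].\]
We are concerned with four conjectures.
\begin{itemize}
\item (Ng \cite[Section 5]{Ng14}) For every knot, the top-dimensional part of $\overline{V_K}$ is a hypersurface. Its reduced equation is the \emph{augmentation polynomial} $\Aug_K(\lambda,\mu,U)$.
\item (Aganagic, Ekholm, Ng and Vafa \cite{AENV14}) For every link, the top-dimensional part of $\overline{V_K}$ is a family, parametrized by $U$, of Lagrangians for the form
\[\omega=\sum_\alpha \dlog\lambda_\alpha\wedge\dlog\mu_\alpha .\]
\item (Ng \cite[Section 5]{Ng14}) For every knot $\Aug_K(0,U,U)=0$, and solving $\Aug_K=0$ near that point gives $\mu=U+(U-1)\gamma_K(U)\lambda+O(\lambda^2)$.
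\item (Aganagic and Vafa \cite{AV12}) $\Aug_K$ is the classical limit of the minimal recurrence for the HOMFLY-PT polynomials of $K$ colored by symmetric powers.
\end{itemize}

\subsection{Decorations}
Our terminology follows the work of Muller and Samuelson on decorated $SL_2(\C)$-local systems \cite{MS13}. They attach vectors to a local system, and obtain invariant functions by pairing these vectors along arcs. To control the relations among such functions, they turn the vectors into matrices by taking outer products, and then work with \emph{concomitants}, that is, equivariant matrix-valued functions.

Similar objects occur in rank $n$, on a disc with $n$ holes. The generators of degree zero knot contact homology are the pairings along arcs, and the outer products give the monodromy. Two concomitants then appear: the monodromy $\X$ around the disc, and the monodromy $\Y$ along a braid. In terms of these, the equations of an augmentation reduce to
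\[ (1-\Y)(1-\X)=1-U,\]
which is the equation of the unknot with matrices in place of numbers (Theorem \ref{thm: matrix}).

\subsection{Results}
Write $V_K(u)\subset(\C^*)^{2r}$ for the slice of $V_K$ at $U=u$. Our first theorem proves the first two conjectures.

\begin{thm}\label{thm: main}
Let $K$ be an oriented link with $r$ components.
\begin{enumerate}
\item For every $u\in\C^*$, the Zariski closure of $V_K(u)$ is isotropic for $\omega$.
\item $\overline{V_K}$ has dimension $r+1$. Each component of that dimension dominates the $U$-line, and its general slice is Lagrangian.
\end{enumerate}
In particular, every knot has an augmentation polynomial, and also a two-variable augmentation polynomial, defined by the curve $\overline{V_K(1)}$.
\end{thm}

Now let $K$ be a knot, and let $K_{d,-1}$ be its cable with $d$ longitudes and $-1$ meridians, so that $K_{1,-1}=K$. Define
\[ \mu_K(\lambda):=U+(U-1)\sum_{d\geq1}\gamma_{K_{d,-1}}(U)\,\lambda^d\in\Z[U^{\pm1}][[\lambda]].\]

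\begin{thm}\label{thm: branch}
For every knot $K$,
\[ \Aug_K(\lambda,\mu_K(\lambda),U)=0.\]
Hence $\mu_K$ is algebraic over $\Q(\lambda,U)$, and its minimal polynomial $\Aug^0_K$ is an irreducible factor of $\Aug_K$.
\end{thm}

So $\Aug_K(0,U,U)=0$, and a branch through this point has the expansion predicted by the third conjecture. Whenever the implicit function theorem determines $\mu$ at this point, it is the only branch. We do not exclude further branches for other knots.

The last theorem is a step toward the fourth conjecture; its terms are defined in Section \ref{section: rec}.

\begin{thm}\label{thm: rec}
For every knot $K$, the polynomial $\Aug^0_K$ divides the classical limit of every recurrence for the symmetrically colored HOMFLY-PT polynomials of $K$. If $\Aug_K$ is irreducible, then $\Aug_K$ itself divides it.
\end{thm}

We do not prove the equality asserted in the fourth conjecture.

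\subsection{Earlier work}
At $U=1$, augmentations are related to representations of the knot group which send meridians to pseudo-reflections, by work of Ng and of Cornwell \cite{Ng14,Cor17}. The linear algebra of tuples of pseudo-reflections in Section \ref{section: boundary} goes back to Killing and Coxeter, and was developed by Boalch \cite{Boa05}. The argument of Section \ref{section: isotropy} follows the one used for the $A$-polynomial in \cite{CCGLS94}.

Lagrangian fillings and large $N$ duality were used in \cite{AENV14} to describe branches of $V_K$, and Diogo and Ekholm \cite{DE20} studied a branch near $\lambda=U=1$ with holomorphic curves. Ekholm and Shende \cite{ES19} interpreted the HOMFLY-PT polynomial as a count of such curves. Closest to Section \ref{section: skein} is the work of Gaiotto, Kannagi and Sanjurjo \cite{GKS25} and of Webster and Zaimi \cite{WZ26}, which identifies abelianized degree zero knot contact homology with the classical limit of a module built from HOMFLY-PT skein theory. To our knowledge, none of these bounds the dimension of $V_K$ from above for all knots. We use none of their results.

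\subsection{Structure of paper}
The first part of the paper is linear algebra and topology.
\begin{itemize}
\item Section 2 describes decorated local systems on a disc, the action of braids on them, and augmentations.
\item Section 3 derives the relation between $\X$ and $\Y$.
\item Section 4 deduces isotropy.
\end{itemize}
The second part is skein theory.
\begin{itemize}
\item Section 5 builds an augmentation from closed braids.
\item Section 6 completes the proofs of Theorems \ref{thm: main} and \ref{thm: branch}.
\item Section 7 proves Theorem \ref{thm: rec}.
\end{itemize}

\section{Decorated local systems on a disc}

\subsection{Braids}\label{section: braids}
Let $D\subset\C$ be the closed disc with diameter $[0,n+1]$, with basepoint $*=n+1$. For $1\leq l\leq n$, let $\Delta_l$ be the disc of radius $1/4$ about $l$, and let $D^\circ$ be $D$ with the interiors of the $\Delta_l$ removed. Paths and braids are composed from left to right.

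Call a path \textbf{low} if its interior lies below the real axis. Let $\tau_l$ be a low path in $D^\circ$ from the lowest point of $\Delta_l$ to $*$. The group $\Pi:=\pi_1(D^\circ,*)$ is free on the loops $x_l$ which follow $\tau_l^{-1}$, go \emph{clockwise} around $\Delta_l$, and return along $\tau_l$. The product $x_1\cdots x_n$ is the clockwise boundary of $D$.

The positive generator $\sigma_k$ of the braid group $B_n$ exchanges $\Delta_k$ and $\Delta_{k+1}$ counterclockwise. Realize $B\in B_n$ by an isotopy of $D$ which is fixed near $\partial D$ and moves the small discs by translations. If $\theta$ is its final homeomorphism, define a permutation $\pi$, elements $w_i\in\Pi$ and an automorphism $\beta$ of $\Pi$ by
\begin{equation}\label{eq: tails}
\theta^{-1}(\Delta_i)=\Delta_{\pi(i)},\qquad \theta^{-1}(\tau_i)\simeq\tau_{\pi(i)}w_i^{-1},\qquad\beta=(\theta^{-1})_*.
\end{equation}
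Then $\beta(x_i)=w_ix_{\pi(i)}w_i^{-1}$, and $\beta$ fixes $x_1\cdots x_n$.

For $B=\sigma_k$, the disc $\Delta_k$ passes below $\Delta_{k+1}$. So $\pi$ is the transposition of $k$ and $k+1$, $w_k=x_k$, and $w_i=1$ for $i\neq k$.

\subsection{Decorations}
Let $R$ be a commutative ring.

\begin{defn}
A \textbf{decorated local system} on $D^\circ$ consists of
\begin{itemize}
\item column vectors $v_1,\dots,v_n\in R^n$, and
\item row vectors $\varphi_1,\dots,\varphi_n$, such that each $\mu_i:=1-\varphi_iv_i$ is a unit.
\end{itemize}
Its \textbf{monodromy} $\rho:\Pi\rightarrow GL_n(R)$ is defined by the outer products
\[\rho(x_i):=1-v_i\varphi_i,\]
and its \textbf{Gram matrix} is $A_{ij}:=\varphi_iv_j$.
\end{defn}

A matrix $A$ is \textbf{admissible} if each $1-A_{ii}$ is a unit. It is then the Gram matrix of its \textbf{standard system}, in which the $v_i$ are the standard basis and the $\varphi_i$ are the rows of $A$.

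Let $I_l$ be the diagonal matrix unit in position $l$. In the standard system, $\rho(x_l)=1-I_lA$. There is a second representation of $\Pi$,
\begin{equation}\label{eq: dual}
\rho^\vee(x_l):=1-AI_l,
\end{equation}
and it satisfies $A\rho(w)=\rho^\vee(w)A$.

\subsection{The action of braids}\label{section: action}
The braid group acts on decorated local systems from the right, with $B$ sending $(v_i,\varphi_i)$ to
\[ v_i':=\rho(w_i)v_{\pi(i)},\qquad\varphi_i':=\varphi_{\pi(i)}\rho(w_i)^{-1}.\]
The new monodromy is $\rho\circ\beta$.

Start with the standard system of $A$. Let $\Phi^R=\Phi^R_B(A)$ be the matrix with columns $v'_i$. Let $\Phi^L=\Phi^L_B(A)$ be the matrix defined by
\begin{equation}\label{eq: PhiL}
\text{row $i$ of }\Phi^L\;=\;\text{row $\pi(i)$ of }\rho^\vee(w_i^{-1}).
\end{equation}
The $\varphi'_i$ are the rows of $\Phi^LA$, so the new Gram matrix is
\[ A\cdot B:=\Phi^LA\Phi^R.\]
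For $B=\sigma_k$, the matrices $\Phi^L$ and $\Phi^R$ differ from the identity only in rows and columns $k,k+1$, where they are
\begin{equation}\label{eq: blocks}
\begin{bmatrix}A_{k+1,k}/\mu_k&1\\1&0\end{bmatrix}\qquad\text{and}\qquad\begin{bmatrix}-A_{k,k+1}&1\\1&0\end{bmatrix}.
\end{equation}
All these matrices have entries in $\Z[A_{ij},\mu_i^{-1}]$. An identity between them may therefore be checked for the generic $A$, where a factor of $A$ can be cancelled. This gives the chain rules
\[\Phi^L_{BB'}(A)=\Phi^L_{B'}(A\cdot B)\,\Phi^L_B(A),\qquad\Phi^R_{BB'}(A)=\Phi^R_B(A)\,\Phi^R_{B'}(A\cdot B).\]
In particular, $\Phi^L$ and $\Phi^R$ are invertible.

\begin{rem}(\emph{Comparison with Ng's notation})
Put $A_{ij}=a_{ij}$ for $i<j$ and $A_{ij}=-a_{ij}\mu_j$ for $i>j$. By \eqref{eq: blocks} and the chain rules, $\Phi^L$ and $\Phi^R$ are the matrices of the same names in \cite{Ng14}, and $A\cdot B$ is the matrix $\phi_B(A)$ there.
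\end{rem}

\subsection{Augmentations}\label{section: aug}
Every admissible matrix can be written uniquely as
\[ A=S-T,\]
with $S=S(A)$ unipotent upper triangular and $T=T(A)$ lower triangular. The diagonal entries of $T$ are the $\mu_i$. Put $\widehat A:=US-T$.

Let $K$ be the closure of $B$. Each component $K_\alpha$ is the closure of a sub-braid, with $n_\alpha$ strands and writhe $\wri_\alpha$. Choose one strand of each component, and let $\Lambda$ be the diagonal matrix with entry
\begin{equation}\label{eq: Lambda}
\lambda_\alpha\,\mu_\alpha^{\wri_\alpha}\,U^{-(\wri_\alpha-n_\alpha+1)/2}
\end{equation}
at the chosen strand of $K_\alpha$, and $1$ at all other strands.

\begin{defn}
An \textbf{augmentation} over a field consists of nonzero scalars $\lambda_\alpha,\mu_\alpha,U$ and a matrix $A$, such that $A_{ii}=1-\mu_\alpha$ when strand $i$ lies on $K_\alpha$, and
\begin{align}
A&=\Lambda\,(A\cdot B)\,\Lambda^{-1},\label{eq: B}\\
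\widehat A&=\Lambda\Phi^LA,\label{eq: C}\\
A&=\widehat A\,\Phi^R\Lambda^{-1}.\label{eq: D}
\end{align}
The set $V_K$ consists of the values $(\lambda_\alpha,\mu_\alpha,U)$ of augmentations over $\C$.
\end{defn}

These are the defining relations of degree zero knot contact homology. The one fact about that theory which we need is that \emph{$V_K$ depends only on the oriented link $K$} \cite{Ng11,EENS13,Ng14}.

Equation \eqref{eq: D} follows from the other two, since $\widehat A\Phi^R\Lambda^{-1}=\Lambda(A\cdot B)\Lambda^{-1}$ by \eqref{eq: C}. Also, the diagonal of \eqref{eq: B} says that $\mu_{\pi(i)}=\mu_i$. So it is enough to find an admissible $A$ satisfying \eqref{eq: B} and \eqref{eq: C}.

\section{The relation between concomitants}

\subsection{The boundary monodromy}\label{section: boundary}
The first concomitant is
\[ \X:=\rho(x_1\cdots x_n).\]
It is unchanged by the action of braids.

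\begin{lemma}\label{lemma: KC}
In any decorated local system, $1-\X=\sum_{i,j}(S^{-1})_{ij}\,v_i\varphi_j$. In the standard system, $1-\X=S^{-1}A$ and $\X=S^{-1}T$.
\end{lemma}
\begin{proof}
Put $\psi_i:=\varphi_i\rho(x_{i+1}\cdots x_n)$. A telescoping sum gives
\[ 1-\rho(x_{i+1}\cdots x_n)=\sum_{j>i}v_j\psi_j\qquad(0\leq i\leq n).\]
For $i\geq1$, multiply on the left by $\varphi_i$ to get $\varphi_i=\sum_jS_{ij}\psi_j$. The case $i=0$ is then the claim.
\end{proof}

\begin{lemma}\label{lemma: ST}
For admissible $A$,
\[ S(A\cdot B)=\Phi^LS\Phi^R,\qquad T(A\cdot B)=\Phi^LT\Phi^R.\]
Moreover, $\Phi^L_B(S-uT)=\Phi^L_B(S-T)$ for every unit $u$.
\end{lemma}
\begin{proof}
Computing $1-\X$ before and after the action of $B$ gives
\[ S^{-1}A=\Phi^R\,S(A\cdot B)^{-1}\,\Phi^LA.\]
Cancel $A$ in the generic case to get the first formula; the second follows by subtraction.

The blocks \eqref{eq: blocks} involve only $S_{k,k+1}$ and $T_{k+1,k}/T_{kk}$, so they are unchanged when $T$ is multiplied by $u$. By the two formulas, this multiplication commutes with the action of each $\sigma_k$, hence with that of $B_n$. The chain rule finishes the proof.
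\end{proof}

\subsection{The monodromy along the braid}
The second concomitant is
\[ \Y:=\Lambda(\Phi^R)^{-1}.\]

\begin{thm}\label{thm: matrix}
Work over a field, in the standard system of an admissible $A$. Let $U\neq0$, and let $\Lambda$ be any invertible diagonal matrix.
\begin{enumerate}
\item If \eqref{eq: B} and \eqref{eq: C} hold, then for all $x\in\Pi$ and all $i$,
\[ \Y\rho(\beta(x))\Y^{-1}=\rho(x),\qquad\Y\rho(w_i)v_{\pi(i)}=\Lambda_{ii}v_i .\]
The matrices $\X$ and $\Y$ commute, and
\[ (1-\Y)(1-\X)=1-U.\]
\item If $U\neq1$, then \eqref{eq: C} implies \eqref{eq: B}.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\Y':=S^{-1}\Lambda\Phi^LS$. By Lemma \ref{lemma: KC}, multiplying \eqref{eq: C} by $S^{-1}$ gives $U-\X=\Y'(1-\X)$, that is,
\begin{equation}\label{eq: unknot}
(1-\Y')(1-\X)=1-U.
\end{equation}

(1) By definition, $\Y v'_i=\Lambda_{ii}v_i$. Equation \eqref{eq: B} reads $\Lambda\Phi^LA=A\Y$, so $\varphi'_i\Y^{-1}=\Lambda_{ii}^{-1}\varphi_i$. Therefore $\Y$ conjugates $v_i'\varphi_i'$ to $v_i\varphi_i$, and so it conjugates $\rho\circ\beta$ to $\rho$. Since $\beta$ fixes $x_1\cdots x_n$, it commutes with $\X$.

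Applying $S(-)$ to \eqref{eq: B} and using Lemma \ref{lemma: ST} gives $S=\Lambda\Phi^LS\Phi^R\Lambda^{-1}$. This says $\Y'=\Y$, and \eqref{eq: unknot} is the stated relation.

(2) If $U\neq1$, then \eqref{eq: unknot} shows that $\Y'$ commutes with $\X$. Conjugating by $S$, we see that $\Lambda\Phi^L$ commutes with $TS^{-1}$. Put $A':=\Lambda(A\cdot B)\Lambda^{-1}$. By Lemma \ref{lemma: ST},
\[ T(A')S(A')^{-1}=(\Lambda\Phi^L)\,TS^{-1}\,(\Lambda\Phi^L)^{-1}=TS^{-1}.\]
An invertible matrix has at most one factorization as a lower triangular matrix times a unipotent upper triangular one. Hence $A'=A$.
\end{proof}

\subsection{Rescaling and direct sums}
Two elementary constructions will be needed in Section \ref{section: proofs}.

\begin{lemma}\label{lemma: rescale}
Let $A$ satisfy \eqref{eq: B} and \eqref{eq: C} for an invertible diagonal $\Lambda$. Let $\Lambda'$ be diagonal, with the same product as $\Lambda$ over each cycle of $\pi$. Then a diagonal conjugate of $A$ satisfies these equations for $\Lambda'$.
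\end{lemma}
\begin{proof}
Replace $(v_i,\varphi_i)$ by $(c_iv_i,c_i^{-1}\varphi_i)$. This conjugates $A$ and $\widehat A$ by the same diagonal matrix, leaves $\rho$ unchanged, and rescales $(v_i',\varphi_i')$ by $(c_{\pi(i)},c_{\pi(i)}^{-1})$. The equations then hold with $\Lambda_{ii}$ replaced by $c_i^{-1}\Lambda_{ii}c_{\pi(i)}$. The $c_i$ can be chosen to give $\Lambda'$.
\end{proof}

\begin{lemma}\label{lemma: sum}
If $(\lambda_\alpha,\mu_\alpha,U)\in V_{K_\alpha}$ for every $\alpha$, with a common $U$, then these values define a point of $V_K$.
\end{lemma}
\begin{proof}
Take augmentations of the sub-braids, and assemble them into one matrix by setting $A_{ij}=0$ when strands $i$ and $j$ lie on different components. At a crossing of different components, both blocks \eqref{eq: blocks} are permutation matrices. At any other crossing they are the blocks for the sub-braid. So each equation for $B$ is the direct sum of the equations for the sub-braids.
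\end{proof}

\section{Isotropy}\label{section: isotropy}

\subsection{A cocycle}
Let $\F$ be an algebraically closed extension of $\C$. For $g,h\in GL_n(\F)$, define
\[ c(g,h):=tr\big(g^{-1}dg\wedge dh\,h^{-1}\big)\in\Omega^2_{\F/\C}.\]
This is the form familiar from the symplectic geometry of character varieties \cite{Wei95}.

\begin{lemma}\label{lemma: cocycle}
The function $c$ is a $2$-cocycle on the discrete group $GL_n(\F)$, with trivial coefficients. If $g$ and $h$ commute and have joint eigenvalues $(g_j,h_j)$, then its value on the torus class $[g|h]-[h|g]$ is
\[ 2\sum_j\dlog g_j\wedge\dlog h_j.\]
\end{lemma}
\begin{proof}
By the Leibniz rule, both $c(gh,k)-c(h,k)$ and $c(g,hk)-c(g,h)$ are equal to
$tr(g^{-1}dg\wedge h\,dk\,k^{-1}h^{-1})$. So $c$ is a cocycle.

Inner automorphisms act trivially on group homology. We may therefore assume that $g$ and $h$ are upper triangular, in which case only their diagonal entries contribute.
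\end{proof}

\subsection{The mapping torus}

\begin{proof}[Proof of Theorem \ref{thm: main}(1)]
Let $Z$ be an irreducible component of the variety of augmentations with $U=u$, and let $\F$ be an algebraic closure of $\C(Z)$. The generic point of $Z$ is an augmentation over $\F$.

The mapping torus $N$ of $\theta|_{D^\circ}$ has fundamental group
\[ \langle\, \Pi,s \mid s\beta(x)s^{-1}=x\text{ for }x\in\Pi\,\rangle.\]
By Theorem \ref{thm: matrix}, sending $s$ to $\Y$ extends $\rho$ to this group. The boundary of $N$ consists of an outer torus and one inner torus for each component of $K$. Orient each by its clockwise circle in $D^\circ$, followed by the direction of $s$. Then, in $H_2(N)$, the outer torus is the sum of the inner tori. We evaluate $c$ on both sides.

The outer torus carries the pair $(\X,\Y)$. Its joint eigenvalues satisfy
\[(1-X_j)(1-Y_j)=1-u.\]
If $u\neq1$, then $Y_j$ is a rational function of $X_j$ over $\C$. If $u=1$, then one of $X_j$ and $Y_j$ equals $1$. In both cases $\dlog X_j\wedge\dlog Y_j=0$, so $c$ vanishes on the outer torus.

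Now let $i$ be a strand of $K_\alpha$, and put
\[ \ell:=(sw_i)(sw_{\pi(i)})\cdots(sw_{\pi^{n_\alpha-1}(i)}).\]
This element commutes with $x_i$ and has degree $n_\alpha$ in $s$. The centralizer of $x_i$ in $\Pi$ is $\langle x_i\rangle$, so $\ell$ agrees with a longitude of the inner torus up to a power of $x_i$. That torus therefore has the class of the pair $(x_i,\ell)$.

By Theorem \ref{thm: matrix}, $v_i$ is an eigenvector of $\rho(\ell)$ with eigenvalue \eqref{eq: Lambda}. The matrix $\rho(x_i)$ acts on $v_i$ by $\mu_\alpha$, and it acts as the identity on $\F^n/\F v_i$. Since $U$ is constant, Lemma \ref{lemma: cocycle} gives the value $2\,\dlog\mu_\alpha\wedge\dlog\lambda_\alpha$ on this torus.

Summing over $\alpha$ shows that $\omega=0$ in $\Omega^2_{\F/\C}$. Let $\F_0\subset\F$ be the function field of the image of $Z$ in $(\C^*)^{2r}$. In characteristic zero, $\Omega^2_{\F_0/\C}\rightarrow\Omega^2_{\F/\C}$ is injective. So $\omega$ vanishes on the smooth locus of the closure of that image.
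\end{proof}

\section{An augmentation made from closed braids}\label{section: skein}

In this section the entries of a Gram matrix are defined by closing up long arcs which follow the braid. Throughout, $U=a^{-2}$.

\subsection{The lowest term of the HOMFLY-PT polynomial}
For an oriented link diagram $L$, put
\[ H(L):=a^{\wri(L)}\,\frac{a-a^{-1}}{z}\,P_L(a,z),\qquad H(\emptyset):=1.\]
Then $H(L_+)-H(L_-)=zH(L_0)$, and $H$ is multiplicative on split diagrams. If $L$ has $c$ components, then $z^cH(L)\in\Z[a^{\pm1},z]$ \cite{LM87}.

Suppose $L$ is divided into nonempty sublinks $L_1,\dots,L_m$. Define their \textbf{cumulant} by
\[ \kappa(L_1,\dots,L_m):=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{J\in\mathcal P}H\Big(\bigcup_{i\in J}L_i\Big),\]
where $\mathcal P$ runs over the set partitions of $\{1,\dots,m\}$. Estimates of the following kind are known (compare \cite{LM87,LP10}).

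\begin{lemma}\label{lemma: cumulant}
If $L$ has $c$ components, then $\kappa(L_1,\dots,L_m)\in z^{2m-2-c}\,\Z[a^{\pm1},z]$.
\end{lemma}
\begin{proof}
We induct on $m$; the case $m=1$ was recalled above. Switch a crossing between $L_i$ and $L_j$, where $i\neq j$. This affects only the partitions with $i$ and $j$ in one block. So $\kappa$ changes by $\pm z$ times the cumulant of the smoothed diagram, in which $L_i$ and $L_j$ are merged into one sublink. That diagram has $m-1$ sublinks and $c-1$ components, so the change is divisible by $z^{2m-2-c}$.

After finitely many switches, $L_1$ lies above the other sublinks. Then $H(L_1)$ factors out of every union containing $L_1$, and the cumulant is zero.
\end{proof}

For a knot diagram $K$, define
\[ \Gamma(K):=\big(zH(K)\big)\big|_{z=0}=a^{\wri(K)}(a-a^{-1})\,\gamma_K(U).\]
If $K'$ and $K''$ are the two components of $K_0$, then the case $m=c=2$ of the lemma gives
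\begin{equation}\label{eq: skein}
\Gamma(K_+)-\Gamma(K_-)=\Gamma(K')\Gamma(K'').
\end{equation}
We apply $\Gamma$ to a braid by taking its closure. It is invariant under conjugation, and
\begin{equation}\label{eq: markov}
\Gamma(b\,\sigma_k^{\pm1}\,b')=a^{\pm1}\,\Gamma(bb')\qquad\text{for }b,b'\in B_k.
\end{equation}

\subsection{Two families of braids}
Fix $B\in B_n$, and a sequence $\delta_0<\delta_1<\cdots$ in $(-1/4,1/4)$. For $1\leq j\leq n$, consider the real points
\[ y_m:=\pi^{-m}(j)+\delta_m\qquad(m\geq0).\]
Thus $y_0\in\Delta_j$, and within each small disc the points appear from left to right in order of their indices.

The \textbf{flow} is the isotopy realizing $B$, followed by a horizontal slide inside the small discs which carries each offset $\delta_m$ to $\delta_{m+1}$. It takes $y_m$ to $y_{m+1}$, and it fixes $*$.

\begin{defn}
For $k\geq1$, let $\bff^j_k$ be the following braid on the points $y_0,\dots,y_{k-1}$.
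\begin{itemize}
\item Apply the flow.
\item Move the point at $y_k$ to $y_0$ along a low path.
\end{itemize}
For $k\geq0$ and $w\in\Pi$, let $\be^j_k(w)$ be the following braid on the points $y_0,\dots,y_{k-1},*$.
\begin{itemize}
\item Apply the flow.
\item Move the point at $*$ to $y_0$ along a low path.
\item Move the point at $y_k$ to $*$ along a low path, and then around the loop $w$.
\end{itemize}
\end{defn}

Each of these braids closes to a knot. Define matrices over $\Z[a^{\pm1}][[t]]$ by
\[ \sF_{ij}:=\sum_{k\geq1,\;y_k\in\Delta_i}\Gamma(\bff^j_k)\,t^k,\qquad
\sE(w)_{ij}:=\sum_{k\geq0,\;y_k\in\Delta_i}\Gamma(\be^j_k(w))\,t^k.\]
The matrix $\sF$ is divisible by $t$, so it is admissible.

\subsection{Three moves}
The next three lemmas use a crossing change, a conjugation and a Markov move, in that order.

\begin{lemma}\label{lemma: move1}
For all $l$ and $w$, we have $\sE(x_lw)=(1-\sF I_l)\,\sE(w)$.
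\end{lemma}
\begin{proof}
Fix $j$ and $k$. While the last point travels around its loop, the others sit at $y_0,\dots,y_{k-1}$. Let $\xi_m$ be the clockwise loop around $y_m$, joined to $*$ by a low path. In the complement of these $k$ points, $x_l$ is the product of the $\xi_m$ with $y_m\in\Delta_l$ and $m<k$, in order of increasing $m$.

Fix one such $m$, and let $\xi$ be the product of the factors preceding $\xi_m$. Compare the braids obtained from the loops $\xi\xi_mw$ and $\xi w$. They differ by a negative full twist of the moving point with $y_m$. By \eqref{eq: skein}, the first value of $\Gamma$ is the second minus $\Gamma(K')\Gamma(K'')$. Here $K'$ and $K''$ are the components of the closed braid in which the full twist is replaced by a half twist. In that braid, the moving point stops at $y_m$, and the point which was at $y_m$ continues to $*$ and around $w$.
\begin{itemize}
\item The component $K'$ passes through $y_m,\dots,y_{k-1}$. It applies the flow, and then moves $y_k$ to $*$, around $\xi$, and to $y_m$. The loop $\xi$ encircles only points of index less than $m$, and these are not on $K'$. After a horizontal slide, $K'$ is therefore the closure of $\bff^l_{k-m}$.
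\item The component $K''$ passes through $y_0,\dots,y_{m-1},*$. It is the closure of $\be^j_m(w)$.
\end{itemize}
The half twist is a crossing between $K'$ and $K''$, so it contributes to the writhe of neither. Summing over $m$,
\[ \Gamma(\be^j_k(x_lw))=\Gamma(\be^j_k(w))-\sum_{0\leq m<k,\;y_m\in\Delta_l}\Gamma(\bff^l_{k-m})\,\Gamma(\be^j_m(w)).\]
Multiply by $t^k$, and sum over the $k$ with $y_k\in\Delta_i$.
\end{proof}

\begin{lemma}\label{lemma: move2}
We have $\sF=t\,\Phi^L_B(\sF)\,\sE(1)$.
\end{lemma}
\begin{proof}
Let $k\geq0$, and suppose $y_{k+1}\in\Delta_i$, so that $y_k\in\Delta_{\pi(i)}$. In $\bff^j_{k+1}$, let the final low path pass through $*$. The braid then has three stages: the flow, the move from $y_{k+1}$ to $*$, and the move from $*$ to $y_0$.

By \eqref{eq: tails}, the first two stages together are homotopic to moving $y_k$ to $*$ along a low path, then around $w_i^{-1}$, and then applying the flow. A cyclic permutation of the stages now gives $\be^j_k(w_i^{-1})$. Hence
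\[ \sF_{ij}=t\,\sE(w_i^{-1})_{\pi(i),j}.\]
By Lemma \ref{lemma: move1}, $\sE(w)=\rho^\vee(w)\sE(1)$ for all $w\in\Pi$, where $\rho^\vee$ is the representation \eqref{eq: dual} of the Gram matrix $\sF$. Now apply \eqref{eq: PhiL}.
\end{proof}

\begin{lemma}\label{lemma: move3}
We have $\sE(1)=a^{-1}\sF+(a-a^{-1})\,S(\sF)$.
\end{lemma}
\begin{proof}
The terms with $k=0$ contribute $a-a^{-1}$ times the identity matrix. Let $k\geq1$. Number the points $y_0,\dots,y_k$ from left to right, and let $p$ and $p'$ be the positions of $y_0$ and $y_k$.

The flow is a braid in $B_k$. The rest of $\be^j_k(1)$ is the word $(\sigma_k^{-1}\cdots\sigma_p^{-1})(\sigma_{p'}\cdots\sigma_k)$. By the braid relations, this word equals
\begin{align*}
(\sigma_{p'-1}\cdots\sigma_{k-1})\;\sigma_k^{-1}\;(\sigma_{k-1}^{-1}\cdots\sigma_p^{-1})&\qquad\text{if }p<p',\\
(\sigma_{p'}\cdots\sigma_{k-1})\;\sigma_k\;(\sigma_{k-1}^{-1}\cdots\sigma_{p-1}^{-1})&\qquad\text{if }p>p'.
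\end{align*}
In either case, deleting the middle letter leaves the word for the low path from $y_k$ to $y_0$. By \eqref{eq: markov}, $\Gamma(\be^j_k(1))$ is $a^{-1}\Gamma(\bff^j_k)$ in the first case and $a\,\Gamma(\bff^j_k)$ in the second.

If $y_k\in\Delta_i$, then the second case occurs exactly when $i<j$. This is the stated formula.
\end{proof}

\begin{prop}\label{prop: solution}
Over the field $\C(a)((t))$, the matrix
\[ A:=S(\sF)-U\,T(\sF)\]
satisfies \eqref{eq: B} and \eqref{eq: C}, with $\Lambda$ equal to the scalar $t/a$. Its diagonal is given by $\mu_j=U(1-\sF_{jj})$.
\end{prop}
\begin{proof}
We have $\widehat A=U\sF$, and $A=U\sF+(1-U)S(\sF)$. By Lemma \ref{lemma: move3}, the latter is $aU\sE(1)$. By Lemma \ref{lemma: ST}, $\Phi^L_B(A)=\Phi^L_B(\sF)$. So Lemma \ref{lemma: move2} gives
\[ \widehat A=Ut\,\Phi^L_B(A)\,\sE(1)=(t/a)\,\Phi^L_B(A)\,A,\]
which is \eqref{eq: C}. Equation \eqref{eq: B} follows from Theorem \ref{thm: matrix}(2).
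\end{proof}

\section{The augmentation polynomial}\label{section: proofs}

\subsection{The distinguished branch}
Let $C_d$ be the closed braid $\sigma_{d-1}^{-1}\cdots\sigma_1^{-1}$ in the annulus, and write $K\star C_d$ for the satellite of a framed knot $K$ with this pattern. If $K$ has framing zero, then $K\star C_d$ is the cable $K_{d,-1}$ with framing $1-d$. Therefore
\begin{equation}\label{eq: cables}
1-\sum_{d\geq1}\Gamma(K\star C_d)\,(a\lambda)^d=1-(a^2-1)\sum_{d\geq1}\gamma_{K_{d,-1}}\lambda^d=\frac{\mu_K(\lambda)}{U}.
\end{equation}

\begin{prop}\label{prop: point}
For a knot $K$, every polynomial which vanishes on $V_K$ vanishes at $(\lambda,\mu_K(\lambda),U)$.
\end{prop}
\begin{proof}
By stabilizing, write $K$ as the closure of a braid $B\in B_n$ of writhe zero. Take the matrix $A$ of Proposition \ref{prop: solution}. By Lemma \ref{lemma: rescale}, a diagonal conjugate of $A$ is an augmentation with
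\[ \lambda U^{(n-1)/2}=(t/a)^n,\qquad\text{that is,}\qquad t^n=a\lambda.\]

Since $\pi$ is an $n$-cycle, $y_k\in\Delta_j$ exactly when $k=nd$ for some $d$. In $\bff^j_{nd}$, each small disc contains $d$ points, and the flow is the blackboard $d$-parallel of $B$. The final move carries the rightmost point of $\Delta_j$ to the leftmost position, below the others. So $\bff^j_{nd}$ closes to $K\star C_d$. By \eqref{eq: cables},
\[ \mu=U(1-\sF_{jj})=\mu_K(\lambda).\]

By the Nullstellensatz, a polynomial which vanishes on all complex augmentations vanishes on all augmentations over extension fields of $\C$.
\end{proof}

\subsection{Proofs of the first two theorems}

\begin{proof}[Proof of Theorem \ref{thm: main}(2)]
By part (1), every slice $V_K(u)$ has dimension at most $r$. As $V_K$ is constructible, $\dim\overline{V_K}\leq r+1$.

For a knot, Proposition \ref{prop: point} shows that no nonzero polynomial in $\lambda$ and $U$ vanishes on $V_K$. So the projection of $V_K$ to the $(\lambda,U)$-plane contains a dense open set. For a link, Lemma \ref{lemma: sum} then shows that the projection to the coordinates $(\lambda_1,\dots,\lambda_r,U)$ has dense image. Hence $\dim\overline{V_K}=r+1$.

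Let $W$ be a component of this dimension. A dense open subset of $W$ lies in $V_K$, so by part (1), $U$ is not constant on $W$. The general slice of $W$ has pure dimension $r$, and it is the closure of its intersection with that open subset. It is therefore Lagrangian.

Finally, let $K$ be a knot and $U=1$. The matrix $A=0$ is an augmentation for every $\lambda$, so $V_K(1)$ contains the line $\mu=1$. By part (1), its dimension is exactly one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: branch}]
By Proposition \ref{prop: point}, the point $(\lambda,\mu_K(\lambda),U)$ lies on $\overline{V_K}$. Its coordinates $\lambda$ and $U$ are algebraically independent, and $\dim\overline{V_K}=2$. So it is the generic point of a two-dimensional component, whose equation $\Aug^0_K$ is an irreducible factor of $\Aug_K$.

The coefficients of $\mu_K$ lie in $\Q(U)$. Expanding in a basis over $\Q(U)$ shows that every polynomial relation between $\lambda$ and $\mu_K$ over a larger field is a linear combination of relations over $\Q(U)$. In particular, $\Aug^0_K$ is the minimal polynomial of $\mu_K$ over $\Q(\lambda,U)$, and also over $\C(a)(\lambda)$.
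\end{proof}

\begin{ex}
For the unknot, every cable $K_{d,-1}$ is trivial. So $\mu_K=(U-\lambda)/(1-\lambda)$, which parametrizes the surface $(1-\lambda)(1-\mu)=1-U$.
\end{ex}

\begin{ex}
The right-handed trefoil has augmentation polynomial \cite{Ng14}
\[ U^3-\mu U^2+(-U^3+\mu U^2-2\mu^2U+2\mu^2U^2+\mu^3U-\mu^4U)\lambda+(\mu^4-\mu^3)\lambda^2.\]
Solving near $(0,U,U)$ gives
\[ \frac{\mu-U}{U-1}=(2U-U^2)\,\lambda+(-5U+17U^2-15U^3+4U^4)\,\lambda^2+\cdots.\]
The first coefficient is $\gamma_K$. By Theorem \ref{thm: branch}, the second is $\gamma_{K_{2,-1}}$.
\end{ex}

\section{Recurrences for the colored HOMFLY-PT polynomials}\label{section: rec}

\subsection{Recurrences and their classical limits}
Put $z=q-q^{-1}$, and give the knot $K$ framing zero. The HOMFLY-PT skein of the annulus is a commutative algebra, and $\langle y\rangle:=H(K\star y)$ is a linear function on it, with $\langle1\rangle=1$.

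Let $h_k$ be the closure of the idempotent in the $k$-strand Hecke algebra on which every $\sigma_i$ acts by $q$. Then $\langle h_k\rangle$ is the HOMFLY-PT polynomial of $K$ colored by the $k$th symmetric power. Put
\[ h(t):=\sum_{k\geq0}h_kt^k,\qquad Z(\lambda):=\langle h(a\lambda)\rangle,\]
and define operators on power series by
\[ (\hat\lambda f)(\lambda):=\lambda f(\lambda),\qquad(\hat\mu f)(\lambda):=Uf(q^{-2}\lambda).\]

\begin{defn}
A \textbf{recurrence} for $K$ is an operator $\mathcal R=\sum c_{ij}(a,q)\,\hat\lambda^i\hat\mu^j$, with finitely many nonzero $c_{ij}\in\Q[a,q]$, such that $\mathcal RZ$ is a polynomial in $\lambda$. Its \textbf{classical limit} is
\[ \mathcal R_1:=\sum c_{ij}(a,1)\,\lambda^i\mu^j\in\Q(a)[\lambda,\mu].\]
\end{defn}

This is the same as a linear recurrence for $\langle h_k\rangle$, valid for large $k$, with coefficients polynomial in $a$, $q$ and $q^{-2k}$. Every knot has a nonzero recurrence \cite{GLL18}. After dividing by a power of $q-1$, its classical limit is nonzero.

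We use the following identity in the skein of the annulus, which is the mirror image of a formula of Morton \cite[Section 3]{Mor02}.
\begin{equation}\label{eq: morton}
h(q^{-1}t)=\Big(1-z\sum_{d\geq1}C_d\,t^d\Big)\,h(qt)
\end{equation}

\subsection{The limit at $q=1$}
Let $\mathcal O$ be the localization of $\Q(a)[q]$ at $q=1$. Its maximal ideal is generated by $z$.

\begin{prop}\label{prop: limit}
The series $\hat\mu Z/Z$ lies in $\mathcal O[[\lambda]]$, and it is congruent to $\mu_K(\lambda)$ modulo $z$.
\end{prop}
\begin{proof}
Let $\mathcal A$ be the $\mathcal O$-algebra generated by the elements $zC_d$. Let $\kappa(y_0,\dots,y_m)$ denote the multilinear cumulant of elements of $\mathcal A$ with respect to $\langle-\rangle$.

A monomial in the $zC_d$ is $z^c$ times a link with $c$ components. A product of monomials gives a satellite whose sublinks are the satellites of the factors. So Lemma \ref{lemma: cumulant} gives
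\begin{equation}\label{eq: bound}
\kappa(y_0,\dots,y_m)\in z^{2m}\mathcal O\qquad\text{for }y_0,\dots,y_m\in\mathcal A.
\end{equation}
(If $m\geq1$ and some $y_i$ is a scalar, then the cumulant is zero.)

By \eqref{eq: morton}, we have $h(q^{-2}a\lambda)=G\,h(a\lambda)$, where
\[ G:=1-\sum_{d\geq1}zC_d\,(a\lambda/q)^d\in\mathcal A[[\lambda]].\]
Take logarithms. The coefficient of $\lambda^d$ in $\log h(a\lambda)$ lies in $(q^{-2d}-1)^{-1}\mathcal A=z^{-1}\mathcal A$. So $h(a\lambda)=e^{\Theta/z}$ for some $\Theta\in\lambda\mathcal A[[\lambda]]$.

Now differentiate the cumulant expansion of $\log\langle e^{\epsilon G+\Theta/z}\rangle$ at $\epsilon=0$. This gives
\[ \frac{Z(q^{-2}\lambda)}{Z(\lambda)}=\frac{\langle Ge^{\Theta/z}\rangle}{\langle e^{\Theta/z}\rangle}=\sum_{m\geq0}\frac{\kappa(G,\Theta,\dots,\Theta)}{m!\,z^m},\]
with $m$ copies of $\Theta$ in the $m$th term. By \eqref{eq: bound}, that term lies in $z^m\lambda^m\mathcal O[[\lambda]]$. The sum is therefore congruent modulo $z$ to $\langle G\rangle$, which reduces to $\mu_K/U$ by \eqref{eq: cables}.
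\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rec}]
Let $\mathcal R$ be a recurrence, with $\mathcal RZ$ of degree at most $N$. Then the operator
\[ \mathcal R':=\prod_{k=0}^N(\hat\mu-Uq^{-2k})\;\mathcal R\]
annihilates $Z$. It has coefficients in $\mathcal O$, and its classical limit is $(\mu-U)^{N+1}\mathcal R_1$.

The series $\hat\mu^jZ/Z$ is a product of $j$ copies of $\hat\mu Z/Z$, with $\lambda$ rescaled by powers of $q$. By Proposition \ref{prop: limit}, it reduces to $\mu_K^j$ modulo $z$. Reducing the equation $\mathcal R'Z/Z=0$ therefore gives
\[ (\mu_K(\lambda)-U)^{N+1}\,\mathcal R_1(\lambda,\mu_K(\lambda))=0.\]
The first factor is nonzero, because $\gamma_K(1)=1$. So $\mathcal R_1$ vanishes on $\mu_K$, and it is divisible by the minimal polynomial $\Aug^0_K$.
\end{proof}

\end{document}
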